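\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\mS}{\mathcal S}
\newcommand{\mF}{\mathcal F}
\newcommand{\mP}{\mathcal P}
\newcommand{\mC}{\mathcal C}
\newcommand{\mO}{\mathcal O}
\newcommand{\mT}{\mathcal T}
\newcommand{\mB}{\mathcal B}
\newcommand{\mf}{\mathfrak}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ad}{\operatorname{ad}}

\title{Poisson summation on Braverman--Kazhdan spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

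\begin{document}
\maketitle

\section{Introduction}

Let $k$ be a global field with adele ring $\A$, and let $G$ be a split simply connected semisimple group over $k$. A parabolic subgroup $P$ with Levi factor $M$ determines the variety $X_P^\circ=[P,P]\backslash G$ and its affine closure $X_P$, which is usually singular. Braverman and Kazhdan \cite{BK99,BK02} constructed a Schwartz space $\mS(X_P)$ and, for every parabolic subgroup $Q$ with the same Levi factor, a generalized Fourier transform $\mF_{P,Q}:\mS(X_P)\to\mS(X_Q)$. The main reason for wanting such transforms is the Poisson summation formula that they should satisfy.

For example, if $G=SL_n$ and $P$ is the stabilizer of a line, then $X_P$ is a vector space and $\mF_{P,Q}$ is the usual Fourier transform. The sum of $f$ over $X_P^\circ(k)$ becomes Fourier invariant once $f(0)$ is added to it. If $G$ has type $E_6$ and $M$ has type $D_5$, then $X_P^\circ$ is the cone of rank one elements in the exceptional Jordan algebra. Gan and Gurevich \cite{GG} show that over a $p$-adic field $\mS(X_P)$ is then the minimal representation of $E_7$, with the Fourier transform giving the action of a Weyl element. Schwartz functions on this cone can be unbounded near the vertex, so $f(0)$ must be replaced by a functional of the germ of $f$.

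In general one expects that each rational point $x$ of $X_P$ carries a functional $\ev_x$, depending only on the germ at $x$, such that the sum of all the $\ev_x$ is Fourier invariant. This is the analogue for $X_P$ of the conjecture made in \cite{BK00} for reductive monoids, that the Poisson functional is supported on the rational points.

Parts of this picture are known. Braverman and Kazhdan gave a summation formula for test functions subject to local restrictions which remove the boundary terms. For maximal $P$, formulas without these restrictions were obtained by Getz--Liu \cite{GL}, Choie--Getz \cite{CG} and Hsu \cite{Hs1}. Their boundary terms are residues of Eisenstein series. The most precise of these results, in \cite{Hs1}, is proved case by case for classical groups and $G_2$. Boundary terms have been expressed through germs only for vector spaces and for cones carrying a minimal representation, by Getz \cite{Ge}, Gurevich--Kazhdan \cite{GK} and Hsu \cite{Hs2}; see the discussion in \cite[\S10]{Mod}.

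In this paper we prove the expected formula for every $G$ and every $P$ when $k$ is a function field. Our main result, Theorem \ref{main}, says that there is a unique system of functionals $\ev_x$, $x\in X_P(k)$, such that $\ev_x(f)=f(x)$ on the open orbit, $\ev_x(f)=0$ as soon as one local component of $f$ vanishes near $x$, and
$$\sum_{x\in X_P(k)}\ev_x(f)=\sum_{y\in X_Q(k)}\ev_y(\mF_{P,Q}f)\qquad\text{for all }f\in\mS(X_P(\A)).$$
The term at a boundary point is the term at the vertex of the transversal slice, and it is given by a closed formula. Over number fields we prove the same summation formula for arbitrary test functions at the finite places, and for translates of spherical Schwartz functions at the archimedean places. We do not treat general archimedean test functions.

The proof takes place in the dual group. Locally in the spectral parameter, a Schwartz function defines an equivariant cohomology class on a fixed point locus in the Springer resolution of a Slodowy slice. If the function is compactly supported in $X_Q^\circ$, the class is supported over the part of the slice opposite to $Q$. The constant term of the degenerate Eisenstein series is the integral of the product of these classes over all places, against a characteristic class made from $L$-functions. Hence a support condition at a single place restricts the global poles, whatever happens at the other places.

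Several ideas here come from earlier work. Kazhdan and Okounkov \cite{KO} interpreted unramified Eisenstein series as genera of Springer varieties, and our way of splitting an $L$-function into two halves is theirs; see also Hegde \cite{He}. The Iwahori fixed vectors in $\mS(X_B)$ were described by equivariant $K$-theory in \cite{BK99}, following Lusztig. Our classes are modelled on the induction theorem of Kazhdan--Lusztig \cite{KL} and on stable envelopes \cite{MO}. The idea of extending the sums over the open orbits to a single invariant functional is due to Braverman and Kazhdan, and Proposition \ref{two} is a restricted formula of their type, which we prove independently.

The paper is arranged as follows. Section \ref{sec:prep} fixes notation. Section \ref{sec:geom} contains the geometry on the dual side. In Section \ref{sec:local} we attach classes to Schwartz functions and deduce the local structure of $\mS(X_P)$. In Section \ref{sec:const} we locate the poles of the constant term, and in Section \ref{sec:main} we prove the main theorem. Section \ref{sec:appl} gives two applications, and Section \ref{sec:nf} deals with number fields.

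\section{Preparation}\label{sec:prep}

\subsection{The varieties $X_P$}\label{varieties}
Fix a pinning of $G$ with maximal torus $T$ and Borel subgroup $B$. Let $\dot w$ be the Tits representative of an element $w$ of the Weyl group $W$. Fix a standard Levi subgroup $M$ and put $B_M=B\cap M$ and $A=M/[M,M]$. Let $\mP(M)$ be the set of parabolic subgroups with Levi factor $M$. Let $\mf B$ be the set of Borel subgroups containing $T$, and $\mf B_M$ the subset of those that meet $M$ in $B_M$. For $P=MU_P\in\mP(M)$ put $B_P=B_MU_P$, and let $\Delta_P$ be the set of simple roots of $B_P$ that are not roots of $M$.

The fundamental weights $\omega_\alpha$, $\alpha\in\Delta_P$, form a basis of $X^*(A)$. The Pl\"ucker maps $p_\alpha$ to the corresponding Weyl modules $V_\alpha$ embed $X_P$ as a closed subvariety of $\prod_\alpha V_\alpha$ (see \cite{RR} for positive characteristic). One has $p_\alpha(mx)=\omega_\alpha(m)^{-1}p_\alpha(x)$ for $m\in A$.

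The parabolic subgroups $R\supset P$ are indexed by the subsets $J\subset\Delta_P$, where $J$ consists of the $\alpha$ that are not roots of the Levi factor $M_R\supset M$. We write $R=R_J$. The $G$-orbit $X_R^\circ$ in $X_P$ is the set where $p_\alpha\ne0$ exactly for $\alpha\in J$. For $J=\emptyset$ it is the vertex $0$. Over any field $F$, the group $G(F)$ is transitive on $X_R^\circ(F)$.

Put $G_R=[M_R,M_R]$, and $Q_R=Q\cap G_R$ for $Q\in\mP(M)$ contained in $R$. The $Q_R$ are exactly the parabolic subgroups of $G_R$ with Levi factor $M\cap G_R$. The abelianization $A_R$ of this Levi factor is a subtorus of $A$. If $g\in G(F)$ represents $x\in X_R^\circ(F)$, then $l\mapsto lg$ identifies $X^\circ_{P_R}$ with the fiber of $X_P^\circ\to X_R^\circ$ over $x$. This map extends to the \emph{slice} $X_{P_R}\to X_P$. It sends the vertex to $x$, and the $p_\alpha$ with $\alpha\notin J$ restrict to the Pl\"ucker maps of $X_{P_R}$, followed by linear embeddings. For a function $f$ on $X_P^\circ(F)$ we put
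$$r_gf(l)=f(lg),\qquad l\in G_R(F).$$

\subsection{The dual group}
Let $\mf g$ be the Lie algebra of the complex dual group, with Cartan subalgebra $\mf t=X^*(T)\otimes\C$. Its roots are the coroots of $G$. For $B'\in\mf B$ let $\Phi(B')$ be the set of positive coroots, and $\mf b_{B'}\supset\mf n_{B'}$ the dual Borel subalgebra and its nilradical. Similarly we have $\Phi_M$, $\mf m$, $\mf u_P$ and the opposite $\bar{\mf u}_P$. The torus $A^\vee\subset T^\vee$ is the center of the dual group of $M$, and we denote its Lie algebra by $\mf a$.

Let $(e,h,e_-)$ be the principal $\mf{sl}_2$-triple of $\mf m$ with $h=2\rho_M$, and put $\mf z=\ker\ad e_-\subset\mf g$. Choose a basis, indexed by a set $I$, of the part of $\mf z$ on which $A^\vee$ has nonzero weights, such that the $i$-th vector has $A^\vee$-weight $\beta_i\in X_*(A)$ and $h$-eigenvalue $-2s_i$. Then $s_i\ge0$. Let $I_P$ be the set of $i$ whose vector lies in $\mf u_P$. There is an involution $i\mapsto\bar\imath$ with $\beta_{\bar\imath}=-\beta_i$ and $s_{\bar\imath}=s_i$. It exchanges $I_P$ and $I\setminus I_P$.

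Characters are not assumed unitary, and we write $\chi^\beta=\chi\circ\beta$. For a character $\chi$ of $A$ put $\lambda_\chi=\chi\,\delta_{B_M}^{-1/2}$, a character of $T$. If the coroot $\beta$ has $h$-eigenvalue $2j$, then $\lambda_\chi^\beta=\chi^\beta|\cdot|^{-j}$. Over a local or a global field we define
$$L_P(\chi)=\prod_{i\in I_P}L(1+s_i,\chi^{\beta_i}),\qquad D_P(\chi)=\prod_{i\in I_P}\ \prod_{j=1-s_i}^{s_i}L(j,\chi^{\beta_i}),$$
where $j$ increases in steps of one. Thus $D_P$ is the product of the factors $L(1,\lambda_\chi^\beta)$ over the weights of $\mf u_P/(\mf z\cap\mf u_P)$. For $B'\in\mf B_M$ put
\begin{equation}\label{a}
a_{B'}(\chi)=D_P(\chi)^{-1}\prod_{\beta\in\Phi(B')\setminus\Phi_M}L(1,\lambda_\chi^\beta).
\end{equation}
In particular $a_{B_P}=L_P$.

\subsection{Intertwining operators}
Let $F$ be a non-archimedean local field with integers $\mO$ and uniformizer $\varpi$, and let $K=G(\mO)$. Fix an additive character $\psi$, and give the root subgroups the self-dual measures. Put $\psi_\beta=\psi$ for $\beta\in\Phi(B)$, and $\psi_\beta=\bar\psi$ otherwise. Let $I_{B'}(\lambda)$ be the normalized principal series and $J_{B',B''}:I_{B'}(\lambda)\to I_{B''}(\lambda)$ the standard intertwining integral. Put
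$$N_{B',B''}(\lambda)=\prod_{\beta\in\Phi(B')\setminus\Phi(B'')}\gamma(0,\lambda^\beta,\psi_\beta)\cdot J_{B',B''},\qquad L_{B'}(\lambda)=\prod_{\beta\in\Phi(B')}L(1,\lambda^\beta).$$
For $B'=w^{-1}Bw$ and $\varphi\in I_{B'}(\lambda)$ put $\ell_{B'}(\varphi)=\varphi(\dot w^{-1})$.

The following facts are standard; see \cite[\S2]{BK99} and \cite[\S3]{BK02}. They reduce to $SL_2$, where $N$ is the Fourier transform on $F^2$.
\begin{enumerate}
\item[(N1)] $N_{B'',B'''}N_{B',B''}=N_{B',B'''}$.
\item[(N2)] $N_{B',B''}\big/\prod_{\beta\in\Phi(B'')\setminus\Phi(B')}L(1,\lambda^\beta)$ is regular in $\lambda$.
\item[(N3)] The operators $N_w:I_B(\lambda)\to I_B(w\lambda)$, $N_w\varphi(g)=(N_{B,w^{-1}Bw}\varphi)(\dot w^{-1}g)$, satisfy $N_{ww'}=N_wN_{w'}$ for all $w,w'$. For a simple coroot $\beta$, the operator $N_{s_\beta}$ is the identity when $\lambda^\beta=1$.
\item[(N4)] If $\lambda$ and $\psi$ are unramified, then $N_{B',B''}(L_{B'}\varphi^\circ)=L_{B''}\varphi^\circ$, where $\varphi^\circ$ denotes the vector equal to $1$ on $K$.
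\end{enumerate}

\subsection{Braverman--Kazhdan operators}
The group $G(F)$ acts on functions on $X_P^\circ(F)$ by right translation, and $A(F)$ acts by $mf(x)=\delta_P^{-1/2}(m)f(mx)$. The Mellin transform
$$f_\chi=\int_{A(F)}\chi(m)^{-1}\,mf\,dm,\qquad \operatorname{vol}A(\mO)=1,$$
lies in the degenerate principal series $I_P(\chi)\subset I_{B_P}(\lambda_\chi)$.

The characters of $A(F)$ form a disjoint union of complex tori. A \emph{rational (regular) section} is a family $f_\chi\in I_P(\chi)$ that vanishes on almost all components, and whose restriction to $K$ is a rational (regular) function of $\chi$ with values in a finite-dimensional space. The Mellin transform identifies the space $\mS_c(X_P^\circ)$ of locally constant functions of compact support with the space of regular sections. It also identifies the Hecke algebra of $A(F)$ with the regular functions of $\chi$ that vanish on almost all components.

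On rational sections define
$$(\mF_{P,Q}f)_\chi=\prod_{i\in I_P\setminus I_Q}\gamma(-s_i,\chi^{\beta_i},\psi_{\beta_i})\cdot J_{B_P,B_Q}f_\chi\ \in I_Q(\chi).$$
Grouping the coroots into $\mf{sl}_2$-strings, we find
\begin{equation}\label{NF}
N_{B_P,B_Q}(\lambda_\chi)f_\chi=\epsilon_{P,Q}\,\frac{D_Q}{D_P}\,(\mF_{P,Q}f)_\chi,\qquad
\epsilon_{P,Q}=\prod_{i\in I_P\setminus I_Q}\epsilon(\tfrac12,\chi^{\beta_i},\psi_{\beta_i})^{2s_i}.
\end{equation}
The $\epsilon$-factors for $i$ and $\bar\imath$ are inverse to each other, so (N1) gives $\mF_{Q,Q'}\mF_{P,Q}=\mF_{P,Q'}$. Up to the normalization of measures and the signs in $\psi_{\beta_i}$, these are the operators of \cite{BK02}, read through the Mellin transform. As there, we put
$$\mS(X_P)=\sum_{Q\in\mP(M)}\mF_{Q,P}\,\mS_c(X_Q^\circ).$$
For the moment this is a space of rational sections. It is realized as a space of functions in Section \ref{sec:local}.

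\section{Classes on Slodowy slices}\label{sec:geom}

In this section $C$ is either $F^\times$ or $k^\times\backslash\A^\times$, and $\nu=|\cdot|$. We regard a character $\lambda_0$ of $T(F)$, respectively of $T(k)\backslash T(\A)$, as a homomorphism $C\to T^\vee$. It grades $\mf g=\bigoplus\mf g_\kappa$ by the characters $\kappa$ of $C$.

Equivariant cohomology is taken with complex coefficients and completed with respect to degree. The cohomology of a point is therefore the ring of formal power series in $z\in\mf t$ or $z\in\mf a$, and a weight $\beta$ is the linear form $\beta(z)$. We write $\Eu$ for the Euler class.

\subsection{The Borel case}
Let $H$ be the connected subgroup of the dual group with Lie algebra $\mf g_{1}$, and let $V=\mf g_{\nu^{-1}}$. The variety $\mB$ of $\lambda_0$-stable Borel subalgebras $\mf b$ is a disjoint union of flag varieties of $H$. Writing $\mf n$ for the nilradical of $\mf b$, put
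$$\tilde V=\{(x,\mf b)\in V\times\mB:\ x\in\mf n\}.$$
This is a vector bundle over $\mB$, and the projection $\pi:\tilde V\to V$ is proper. The $T^\vee$-fixed points are the $(0,\mf b_{B'})$ with $B'\in\mf B$.

The next lemma is an argument of the type introduced in \cite{GKM}.

\begin{Lem}\label{gkm}
Let $B_1\in\mf B$, let $\bar{\mf n}_1$ be the nilradical opposite to $\mf n_{B_1}$, and put $Y=\pi^{-1}(V\cap\bar{\mf n}_1)$. Let $(c_{B'})_{B'\in\mf B}$ be power series on $\mf t$ such that
\begin{enumerate}
\item[(a)] $\beta$ divides $c_{B'}-c_{s_\beta B'}$ whenever $\lambda_0^\beta=1$;
\item[(b)] $\beta$ divides $c_{B'}$ whenever $\beta\in\Phi(B')\cap\Phi(B_1)$ and $\lambda_0^\beta=\nu^{-1}$.
\end{enumerate}
Then $(c_{B'})$ is the restriction to the fixed points of a linear combination, with power series coefficients, of classes of closed $T^\vee$-stable subvarieties of $Y$.
\end{Lem}

\begin{proof}
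The class of such a subvariety satisfies (a), by restriction to the invariant curve in $\mB$ that joins $B'$ and $s_\beta B'$. It satisfies (b), because its restriction to the fiber $V\cap\mf n_{B'}$ is supported on the subspace $V\cap\mf n_{B'}\cap\bar{\mf n}_1$.

The Borel subgroup of $H$ with Lie algebra $\mf t+(\bar{\mf n}_1\cap\mf g_1)$ preserves $Y$. Its orbits on $\mB$ are cells $O_{B'}$, one through each fixed point. The part $Y_{B'}$ of $Y$ lying over $O_{B'}$ is a vector bundle. The class of its closure vanishes at the fixed points other than $B'$ whose cells have dimension at least $\dim O_{B'}$. At $B'$ it equals the product of the normal weights, namely
$$\{\beta\in\Phi(B_1)\setminus\Phi(B'):\lambda_0^\beta=1\}\ \cup\ \{\beta\in\Phi(B_1)\cap\Phi(B'):\lambda_0^\beta=\nu^{-1}\}.$$
These are distinct elements of $\Phi(B_1)$, so no two are proportional.

Choose $B'$ with $c_{B'}\ne0$ and $\dim O_{B'}$ maximal. For $\beta$ in the first set, the curve joining $B'$ and $s_\beta B'$ lies in $O_{s_\beta B'}$ apart from the point $B'$. So that cell has larger dimension, $c_{s_\beta B'}=0$, and $\beta$ divides $c_{B'}$ by (a). For $\beta$ in the second set the same holds by (b). We may therefore subtract a multiple of $[\overline{Y_{B'}}]$ to make $c_{B'}$ zero, and conclude by induction.
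\end{proof}

\subsection{The slice}
From now on $\lambda_0=\lambda_{\chi_0}$ for a character $\chi_0$ of $A$. Then $e\in V$, and $V\cap\mf m$ is spanned by the simple root vectors of $\mf m$. Put
$$\mf s=V\cap\mf z,\qquad S=e+\mf s,\qquad\tilde S=\pi^{-1}(S).$$
The space $\mf s$ is spanned by the basis vectors with index in
\begin{equation}\label{I0}
I(\chi_0)=\{i\in I:\ \chi_0^{\beta_i}=\nu^{-1-s_i}\}.
\end{equation}
The Slodowy slice is transversal, that is, $[\mf g,x]+\mf z=\mf g$ for all $x\in e+\mf z$ \cite[\S7.4]{Sl}. Taking graded pieces gives $[\mf g_1,x]+\mf s=V$ for $x\in S$. Since $\pi$ is $H$-equivariant, it is transversal to $S$. So $\tilde S$ is smooth, and its codimension in $\tilde V$ is that of $S$ in $V$.

The torus $A^\vee$ acts on $\tilde S$, and $e$ is its only fixed point in $S$. As $e$ lies in only one Borel subalgebra of $\mf m$, the fixed points in $\tilde S$ are the $(e,\mf b_{B'})$ with $B'\in\mf B_M$.

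\begin{Def}
A family $(c_{B'})_{B'\in\mf B_M}$ of power series on $\mf a$ is \emph{geometric} if it is the restriction to the fixed points of a class in $H^*_{A^\vee}(\tilde S)$. It is \emph{supported on} an $A^\vee$-stable subspace $\mf s'\subset\mf s$ if the class can be chosen to vanish on the complement of $\pi^{-1}(e+\mf s')$.
\end{Def}

Geometric families form a ring, and those supported on $\mf s'$ form an ideal in it.

\begin{Lem}\label{divide}
Let $B_1=\bar B_MU_P$, where $\bar B_M\subset M$ is opposite to $B_M$, and let $(c_{B'})$ be as in Lemma \ref{gkm}. Put $E=(V\cap\mf u_P)/(\mf s\cap\mf u_P)$. Then the family $c_{B'}|_{\mf a}/\Eu(E)$, $B'\in\mf B_M$, consists of power series. It is geometric and supported on $\mf s\cap\bar{\mf u}_P$.
\end{Lem}

\begin{proof}
We have $\bar{\mf n}_1=\mf n_{B_M}\oplus\bar{\mf u}_P$. So the affine subspaces $S$ and $V\cap\bar{\mf n}_1$ of $V$ meet in $S'=e+(\mf s\cap\bar{\mf u}_P)$, and the excess normal bundle is the constant bundle with fiber $V/(\mf s+V\cap\bar{\mf n}_1)\simeq E$.

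Let $\iota:S\to V$ and $\iota':S'\to V\cap\bar{\mf n}_1$ be the inclusions. For an invariant subvariety $Y'\subset Y$, the excess intersection formula \cite[Theorem 6.3]{Fu}, in its equivariant form \cite{EG}, gives
$$\iota^![Y']=\Eu(E)\cap\iota'^{\,!}[Y']$$
in the $A^\vee$-equivariant Chow group of $\pi^{-1}(S')$. By transversality, the image of the left side in $H^*_{A^\vee}(\tilde S)$ is the restriction of the class of $Y'$. Finally, an $A^\vee$-equivariant class on $\tilde V$ has the same restriction to $(e,\mf b_{B'})$ as to $(0,\mf b_{B'})$, because a line of fixed points joins them. Now apply Lemma \ref{gkm}.
\end{proof}

\begin{Lem}\label{integrate}
If $(c_{B'})$ is geometric and supported on $\mf s'$, then
$$\Eu(\mf s')\sum_{B'\in\mf B_M}\frac{c_{B'}}{\Eu(T_{B'}\tilde S)}$$
is a power series.
\end{Lem}

\begin{proof}
Let $c$ be the class. By the localization formula for the proper map $\pi:\tilde S\to S$, the sum is $(\pi_*c)|_e/\Eu(\mf s)$. The class $\pi_*c$ vanishes off $e+\mf s'$, so it is divisible by $\Eu(\mf s/\mf s')$.
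\end{proof}

\subsection{The bundles $\mT_\kappa$}
For a character $\kappa$ of $C$ and $(x,\mf b)\in\tilde S$, consider the maps
$$\mf b_{\kappa\nu}\longrightarrow\mf g_{\kappa\nu}\oplus\mf n_\kappa\longrightarrow(\mf g/\mf z)_\kappa,\qquad y\mapsto(y,-[y,x]),\quad(y,y')\mapsto[y,x]+y'.$$
They form a complex. The first map is injective, and the second is surjective by transversality. So the middle cohomology is an $A^\vee$-equivariant vector bundle $\mT_\kappa$ on $\tilde S$, with class
\begin{equation}\label{T}
[\mT_\kappa]=[(\mf g/\mf b)_{\kappa\nu}]+[\mf n_\kappa]-[(\mf g/\mf z)_\kappa].
\end{equation}
For $\kappa=\nu^{-1}$ this is the class of the tangent bundle of $\tilde S$. At a fixed point, the multiplicity of the zero weight in $\bigoplus_\kappa\mT_\kappa$ is $2\dim\mf n_{B_M}-\dim\mf m+\operatorname{rank}\mf m=0$. Hence all weights of each $\mT_\kappa$ are nonzero.

\section{The space $\mS(X_P)$}\label{sec:local}

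In this section $F$ is a non-archimedean local field.

\subsection{The class of a Schwartz function}
For $f\in\mS(X_P)$ and $B'\in\mf B_M$ define
$$c_{B'}(f,\chi)=a_{B'}(\chi)^{-1}\,\ell_{B'}\big(N_{B_P,B'}(\lambda_\chi)f_\chi\big).$$
By \eqref{NF} and (N1), the same definition for $Q$ gives
\begin{equation}\label{cF}
c_{B'}(\mF_{P,Q}f,\chi)=\epsilon_{P,Q}(\chi)^{-1}c_{B'}(f,\chi).
\end{equation}
We expand functions of $\chi$ at a point $\chi_0$ by writing $\chi=\chi_0|\cdot|^z$ with $z\in\mf a$.

\begin{Prop}\label{class}
For every $\chi_0$, the functions $c_{B'}(f,\chi)$ are holomorphic at $\chi_0$, and their expansions form a geometric family. If $\mF_{P,Q}f\in\mS_c(X_Q^\circ)$, this family is supported on $\mf s\cap\bar{\mf u}_Q$.
\end{Prop}

\begin{proof}
By \eqref{cF} and the definition of $\mS(X_P)$, it suffices to treat $f\in\mS_c(X_P^\circ)$ and $Q=P$. Let $B_1=\bar B_MU_P$ and $\lambda=\lambda_0|\cdot|^z$ with $z\in\mf t$. Choose a linear projection $z\mapsto z'$ of $\mf t$ onto $\mf a$. Let $\varphi_\lambda\in I_{B_1}(\lambda)$ be the vector that agrees on $K$ with $f_\chi$, for $\chi=\chi_0|\cdot|^{z'}$. Put
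$$c'_{B'}(z)=L_{B'}(\lambda)^{-1}\,\ell_{B'}\big(N_{B_1,B'}(\lambda)\varphi_\lambda\big),\qquad B'\in\mf B.$$

We check the hypotheses of Lemma \ref{gkm}. By (N2), the product of $c'_{B'}$ with $\prod_{\beta\in\Phi(B')\cap\Phi(B_1)}L(1,\lambda^\beta)$ is holomorphic. This shows that $c'_{B'}$ is holomorphic and satisfies (b). For (a), let $\lambda_0^\beta=1$ and let $z$ be a generic point of the hyperplane $\beta(z)=0$. Then $s_\beta\lambda=\lambda$, so $L_{s_\beta B'}(\lambda)=L_{B'}(\lambda)$. All the operators $N$ are regular at $\lambda$. By (N3), $N_{s_\beta}$ is the identity on $I_B(\lambda)$, since $\beta$ is conjugate to a simple coroot. If $B'=w^{-1}Bw$ and $\varphi'=N_{B_1,B}\varphi_\lambda$, the numerators of $c'_{B'}$ and $c'_{s_\beta B'}$ are $N_w\varphi'(1)$ and $N_{ws_\beta}\varphi'(1)$. They are equal, which proves (a).

Now let $z\in\mf a$ and $B'\in\mf B_M$, and write $N_{B_1,B'}=N_{B_P,B'}N_{B_1,B_P}$. We have
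$$\frac{N_{B_1,B_P}}{\prod_{\beta\in\Phi(B_M)}L(1,\lambda^\beta)}=\prod_{\beta\in\Phi(\bar B_M)}\frac{\epsilon(0,\lambda^\beta,\psi_\beta)}{L(0,\lambda^\beta)}\cdot J_{B_1,B_P}.$$
On $\mf a$ the scalar on the right is a nonzero constant, because each $\lambda^\beta$ in it is a fixed positive power of $|\cdot|$. For $g\in K$, the function $m\mapsto(\chi\delta_P^{1/2})(m)^{-1}\varphi_\lambda(mg)$ is $f_\chi(g)$ times the spherical vector of the representation of $M$ induced from $\delta_{\bar B_M}^{1/2}$. The integral $J_{B_1,B_P}$ converges on this vector and sends it to a positive constant function. So $J_{B_1,B_P}\varphi_\lambda$ is a nonzero constant times $f_\chi$. It follows that
$$c_{B'}(f,\chi)=\text{const}\cdot D_P(\chi)\,c'_{B'}(z),\qquad z\in\mf a,$$
with a constant independent of $B'$. The local factor $L(1,\lambda^\beta)^{-1}$ is a unit times $\beta(z)$ if $\lambda_0^\beta=\nu^{-1}$, and is a unit otherwise. Hence $D_P^{-1}$ is a unit times $\Eu(E)$, and Lemma \ref{divide} finishes the proof.
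\end{proof}

\subsection{Good sections}
The functions $L_Q^{-1}$, $Q\in\mP(M)$, have no common zero. Indeed, $L_Q^{-1}(\chi)\neq0$ if $\re\chi$ lies in the closed chamber of $Q$. So, given finitely many components, there are elements $u_Q$ of the Hecke algebra of $A(F)$ such that
\begin{equation}\label{unity}
u_Q\ \text{ is divisible by }L_Q^{-1},\qquad\sum_{Q\in\mP(M)}u_Q=1\ \text{ on the given components}.
\end{equation}

The next proposition identifies $\mS(X_P)$ with a space of good sections, as in \cite{GHL}. For maximal parabolic subgroups of classical groups and $G_2$, it and Proposition \ref{locality} are due to Hsu \cite{Hs1}.

\begin{Prop}\label{good}
A rational section $f$ lies in $\mS(X_P)$ if and only if $L_Q^{-1}\mF_{P,Q}f$ is regular for every $Q\in\mP(M)$. In that case $\mF_{P,Q}(u_Qf)\in\mS_c(X_Q^\circ)$.
\end{Prop}

\begin{proof}
If $f\in\mS(X_P)$, apply Proposition \ref{class} with $B'=B_Q$ to all translates of $\mF_{P,Q}f$. This gives the regularity. Conversely, if the condition holds, then each $\mF_{P,Q}(u_Qf)$ is regular, and $f=\sum u_Qf$.
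\end{proof}

In particular $f\in\mS(X_P)$ is $L_P$ times a regular section. Expanding $L_P$ into geometric series realizes $f$ as a smooth function on $X_P^\circ(F)$, whose Mellin transform converges when $\re\chi$ is in the closed chamber of $P$. From now on we regard $\mS(X_P)$ as a space of functions. By the Plancherel theorem it is the space defined in \cite{BK02}.

The expansion involves only translates by products of the elements $\beta_i(\varpi)$, $i\in I_P$, and $\la\omega_\alpha,\beta_i\ra\ge0$. So every $p_\alpha$ is bounded on the support of $f$, and this support has compact closure in $X_P(F)$. We say that $f$ \emph{vanishes near} $x\in X_P(F)$ if $x$ is not in this closure.

The \emph{basic function} $b_P$ is defined by $(b_P)_\chi=L_P(\chi)\varphi^\circ$ for unramified $\chi$, and $(b_P)_\chi=0$ otherwise. It is nonnegative, supported in $X_P(\mO)$, and equal to $1$ on $X_P^\circ(\mO)$. Suppose that $\psi$ is unramified. Then (N4) gives $\mF_{P,Q}b_P=b_Q$, so $b_P\in\mS(X_P)$, and it also gives $c_{B'}(b_P,\chi)=1$ for unramified $\chi$.

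\subsection{Restriction to slices}

\begin{Prop}\label{restrict}
Let $R\supset P$, $g\in G(F)$ and $f\in\mS(X_P)$. Then $r_gf\in\mS(X_{P_R})$, and
$$r_g\mF_{P,Q}f=\mF_{P_R,Q_R}r_gf\qquad\text{for all }Q\subset R.$$
If $g\in K$, then $r_gb_P=b_{P_R}$.
\end{Prop}

\begin{proof}
For $Q\subset R$ we have $L_Q=L_{Q_R}L^R$. Here $L^R$ is the product of the factors whose basis vector lies in $\mf u_R$, and it does not depend on $Q$. Given a character $\chi'$ of $A_R(F)$, extend it to a character $\chi_1$ of $A(F)$ with $\la\re\chi_1,\beta_i\ra>0$ for all $i$ occurring in $L^R$. Fourier inversion gives
\begin{equation}\label{partial}
(r_gf)_{\chi'}(l)=\int f_{\chi_1\eta}(lg)\,d\eta,
\end{equation}
where $\eta$ runs over the unitary characters of $(A/A_R)(F)$. This holds first when $\re\chi'$ is in the chamber of $P_R$.

The factor $L_{P_R}$ depends only on $\chi'$, and what remains of the integrand is $L^R$ times a regular function. The $\beta_i$ occurring in $L^R$ project to nonzero elements of a strictly convex cone in $X_*(A/A_R)\otimes\mathbb R$. So only finitely many terms of the expansion of $L^R$ contribute to the integral. Thus $L_{P_R}^{-1}r_gf$ is regular, and \eqref{partial} continues to all $\chi'$. For $f=b_P$ and $g\in K$ only the constant term of $L^R$ contributes, which proves the last assertion.

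The same applies to $\mF_{P,Q}f$. The $\gamma$-factors in $\mF_{P,Q}$ depend only on $\chi'$, and $J_{B_P,B_Q}$ is an integral over a subgroup of $G_R$. So both commute with the integral in \eqref{partial}, which gives the displayed identity. Proposition \ref{good} for $G_R$ now shows that $r_gf\in\mS(X_{P_R})$.
\end{proof}

\begin{Prop}\label{locality}
Let $f\in\mS(X_P)$.
\begin{enumerate}
\item Let $\alpha\in\Delta_P$ and $R=R_{\{\alpha\}}$. If $\|p_\alpha\|$ is bounded below on the support of $f$, then $f\in\sum_{Q\subset R}\mF_{Q,P}\mS_c(X_Q^\circ)$.
\item If $\phi$ is locally constant on $X_P(F)$, then $\phi f\in\mS(X_P)$.
\item If $f$ vanishes near $0$, then $f=\sum_{\alpha\in\Delta_P}f_\alpha$, where $f_\alpha\in\mS(X_P)$ and $\|p_\alpha\|$ is bounded below on the support of $f_\alpha$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $R=R_{\{\alpha\}}$ and $\phi\in\mS_c(X_R^\circ)$. We pull $\phi$ back to each $X_Q^\circ$ with $Q\subset R$. Choose elements $u_Q$, $Q\subset R$, in the Hecke algebra of $A_R(F)$ as in \eqref{unity} for the group $G_R$, with $\sum u_Qf=f$. Put $f_Q=\phi\cdot u_Q\mF_{P,Q}f$.

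By Propositions \ref{good} and \ref{restrict}, every $r_gf_Q$ has compact support. The function $f_Q$ is fixed by an open subgroup of $G(F)$, and finitely many orbits of this subgroup cover the support of $\phi$. So $f_Q\in\mS_c(X_Q^\circ)$. By Proposition \ref{restrict}, $r_g\mF_{Q,P}f_Q=\phi(g)\,u_Qr_gf$ for all $g$. Hence
$$\phi f=\sum_{Q\subset R}\mF_{Q,P}f_Q.$$
In the situation of (1) we can choose $\phi$ with $\phi f=f$, which proves (1).

On a compact subset of $\prod V_\alpha(F)$, a locally constant function is a polynomial in functions $\phi_\alpha\circ p_\alpha$, with $\phi_\alpha$ locally constant and compactly supported in $V_\alpha(F)\setminus\{0\}$. So (2) follows from what we have just shown. For (3), choose $\varepsilon>0$ such that $\max_\alpha\|p_\alpha\|\ge\varepsilon$ on the support of $f$. Partition the support according to the first $\alpha$ with $\|p_\alpha\|\ge\varepsilon$, and use (2).
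\end{proof}

\section{The constant term}\label{sec:const}

Until Section \ref{sec:nf}, $k$ is a function field. Fix a nontrivial character $\psi$ of $k\backslash\A$. Let $\mS(X_P(\A))$ be the restricted tensor product of the local spaces with respect to the basic functions. The operators $\mF_{P,Q}$ and $r_g$, for $g\in G(k)$, are defined on it place by place.

\begin{Def}
For $Q\in\mP(M)$, let $\mC_Q\subset\mS(X_P(\A))$ be the span of the functions $\otimes f_v$ such that $\mF_{P,Q}f_v\in\mS_c(X_Q^\circ(k_v))$ for at least one place $v$.
\end{Def}

Let $\chi$ be a character of $A(k)\backslash A(\A)$. For $\re\chi$ deep in the chamber of $P$ we have the convergent Eisenstein series
$$E(f,\chi)(g)=\sum_{\gamma\in P(k)\backslash G(k)}f_\chi(\gamma g).$$
By the Bruhat decomposition, its constant term along $B$ at $g$ is $Z(gf,\chi)$, where
$$Z(f,\chi)=\sum_{B'\in\mf B_M}\ell_{B'}(J_{B_P,B'}f_\chi).$$
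For $f=\otimes f_v$, the identity (N4) at almost all places and the functional equation of Hecke $L$-functions give
\begin{equation}\label{Z}
Z(f,\chi)=\sum_{B'\in\mf B_M}a_{B'}(\chi)\prod_vc_{B'}(f_v,\chi_v).
\end{equation}
Here $a_{B'}$ is formed from global $L$-functions, and almost all factors of the product are $1$. This continues $Z$ meromorphically. Globally $\epsilon_{P,Q}D_Q/D_P=1$, again by the functional equation, so \eqref{cF} gives
\begin{equation}\label{ZF}
Z(\mF_{P,Q}f,\chi)=Z(f,\chi).
\end{equation}

Fix a global character $\chi_0$, write $\chi=\chi_0|\cdot|^z$, and let $\tilde S$ be the variety attached to $\chi_0$ with $C=k^\times\backslash\A^\times$.

\begin{Lem}\label{genus}
The family $a_{B'}(\chi)\Eu(T_{B'}\tilde S)$ is geometric.
\end{Lem}

\begin{proof}
For a Hecke character $\kappa$ write $L(1+s,\kappa)=s^{m(\kappa)}U_\kappa(s)$, where $U_\kappa$ is a unit at $s=0$. Put $\kappa^*=\kappa^{-1}\nu^{-1}$. The functional equation gives $m(\kappa^*)=m(\kappa)$. We have $m(1)=m(\nu^{-1})=-1$, and $m(\kappa)\ge0$ otherwise. If $\kappa=\kappa^*$, then $m(\kappa)$ is the central order of vanishing for a character of order at most two. It is even, because the root number of such a character is $1$. So we can choose integers $n(\kappa)$ with
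$$n(\kappa)+n(\kappa^*)=m(\kappa),\qquad n(\nu^{-1})=-1,\qquad n(\kappa)\ge0\ \text{ for }\kappa\ne\nu^{-1}.$$

Write $\Eu'$ for the product of the nonzero weights of a representation of $A^\vee$. In what follows the bundles $\mf n_\kappa$ and $(\mf g/\mf b)_\kappa$ are restricted to the fixed point $B'$. The product in \eqref{a} equals
$$\prod_{\beta\in\Phi(B')\setminus\Phi_M}U_{\lambda_0^\beta}(\beta(z))\cdot\prod_\kappa\Eu'(\mf n_\kappa)^{m(\kappa)}.$$
Up to a nonzero constant coming from $\Phi(B_M)$, the first factor is the restriction of a product of multiplicative characteristic classes of the bundles $\mf n_\kappa$. So it is geometric. The Killing form makes $\mf n_{\kappa^*}$ dual to $(\mf g/\mf b)_{\kappa\nu}$, so the second factor is
$$\pm\prod_\kappa\big(\Eu'(\mf n_\kappa)\,\Eu'((\mf g/\mf b)_{\kappa\nu})\big)^{n(\kappa)}.$$
The sign depends only on the ranks of the bundles. It is therefore locally constant on $\tilde S$, and hence geometric.

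Similarly, $D_P$ is a unit times $\prod_\kappa\Eu'((\mf u_P/\mf z\cap\mf u_P)_\kappa)^{m(\kappa)}$. The form $(e_-,[y,y'])$ on $\mf g/\mf z$, where $(\ ,\ )$ is the Killing form, is nondegenerate. It makes $(\mf u_P/\mf z\cap\mf u_P)_{\kappa^*}$ dual to $(\bar{\mf u}_P/\mf z\cap\bar{\mf u}_P)_\kappa$. So $D_P$ is a unit times $\prod_\kappa\Eu'((\mf g/\mf z)_\kappa)^{n(\kappa)}$.

By \eqref{T}, $a_{B'}$ is thus a geometric family times $\prod_\kappa\Eu(\mT_\kappa)^{n(\kappa)}$. The only negative exponent is $n(\nu^{-1})=-1$, and $\Eu(\mT_{\nu^{-1}})=\Eu(T_{B'}\tilde S)$.
\end{proof}

\begin{Thm}\label{poles}
If $f\in\mC_Q$, then
$$Z(f,\chi)\prod_{i\in I(\chi_0)\setminus I_Q}\beta_i(z)$$
is holomorphic at $\chi_0$, where $I(\chi_0)$ is defined by \eqref{I0}.
\end{Thm}

\begin{proof}
We may assume that $f=\otimes f_v$, and that $\mF_{P,Q}f_{v_0}$ has compact support in $X_Q^\circ(k_{v_0})$. Let $\mf s_v$ and $\tilde S_v$ be the objects attached to the local component $\chi_{0,v}$. Since $k_v^\times$ maps to $C$, we have $\mf s\subset\mf s_v$ and $\tilde S\subset\tilde S_v$, and the two varieties have the same fixed points.

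Restrict the classes given by Proposition \ref{class} from $\tilde S_v$ to $\tilde S$. Then every family $c_{B'}(f_v,\chi_v)$ is geometric on $\tilde S$, and the one at $v_0$ is supported on $\mf s'=\mf s\cap\bar{\mf u}_Q$. By Lemma \ref{genus}, the sum \eqref{Z} has the form considered in Lemma \ref{integrate}. The weights of $\mf s'$ are the $\beta_i$ with $i\in I(\chi_0)\setminus I_Q$. Finally, a meromorphic germ that is a formal power series is holomorphic.
\end{proof}

\begin{Cor}\label{tube}
If $f\in\mC_Q\cap\mC_{Q'}$, then $Z(f,\chi)$ is holomorphic on the tube
$$\Omega_{Q,Q'}=\{\chi:\ \la\re\chi,\beta_i\ra>1+s_i\ \text{ for all }i\in I_Q\cap I_{Q'}\}.$$
\end{Cor}

\begin{proof}
A polar divisor through $\chi_0$ is a hyperplane $\beta_i(z)=0$ with $i\in I(\chi_0)\setminus I_Q$. It is also a hyperplane $\beta_{i'}(z)=0$ with $i'\in I(\chi_0)\setminus I_{Q'}$. The weights $\beta_i$ and $\beta_{i'}$ are proportional, and both are negative on $\re\chi_0$. So they are positive multiples of each other, and $i\notin I_{Q'}$. Then $\bar\imath\in I_Q\cap I_{Q'}$ and $\la\re\chi_0,\beta_{\bar\imath}\ra=1+s_{\bar\imath}$. Hence $\chi_0\notin\Omega_{Q,Q'}$.
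\end{proof}

\section{Main Theorem}\label{sec:main}

\begin{Thm}\label{main}
Let $k$ be a function field. There is a unique system of linear functionals $\ev_x$ on $\mS(X_P(\A))$, indexed by $P\in\mP(M)$ and $x\in X_P(k)$, with the following properties.
\begin{enumerate}
\item If $x\in X_P^\circ(k)$, then $\ev_x(f)=f(x)$.
\item If $f=\otimes f_v$ and $f_v$ vanishes near $x$ for some place $v$, then $\ev_x(f)=0$.
\item For all $P,Q\in\mP(M)$ and all $f\in\mS(X_P(\A))$,
$$\sum_{x\in X_P(k)}\ev_x(f)=\sum_{y\in X_Q(k)}\ev_y(\mF_{P,Q}f).$$
\end{enumerate}
The functional $\Theta_P=\sum_x\ev_x$ is invariant under $G(k)\times A(k)$. The terms $\ev_x$ are given by the formulas \eqref{ThetaJ} and \eqref{ev} below.
\end{Thm}

The sums are finite by (2), since the support of $f$ has compact closure in $X_P(\A)$, and $X_P(k)$ is closed and discrete. We put
$$\theta_Q(f)=\sum_{y\in X_Q^\circ(k)}\mF_{P,Q}f(y),\qquad f\in\mS(X_P(\A)).$$
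We first derive the theorem from Propositions \ref{two} and \ref{cancel}, which are proved afterwards.

\begin{proof}
\emph{Step 1. There is a unique functional $\Theta_P$ that equals $\theta_Q$ on $\mC_Q$ for all $Q$.}
Fix a place $v$. Given finitely many functions, choose elements $u_Q$ at $v$ as in \eqref{unity}, whose sum acts as the identity on those functions. They preserve every $\mC_{Q'}$, and $u_Qf\in\mC_Q$ by Proposition \ref{good}. So the spaces $\mC_Q$ span $\mS(X_P(\A))$, which gives uniqueness.

For existence, suppose that $\sum_Qf_Q=0$ with $f_Q\in\mC_Q$. By Proposition \ref{two}, $\theta_Q$ and $\theta_{Q'}$ agree on $\mC_Q\cap\mC_{Q'}$. Hence
$$\sum_Q\theta_Q(f_Q)=\sum_{Q,Q'}\theta_Q(u_{Q'}f_Q)=\sum_{Q,Q'}\theta_{Q'}(u_{Q'}f_Q)=0,$$
as needed. By uniqueness, $\Theta_P$ is $G(k)\times A(k)$-invariant and $\Theta_Q\circ\mF_{P,Q}=\Theta_P$. This step applies equally to each group $G_R$.

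\smallskip
\emph{Step 2. Construction of $\ev_x$.}
Let $J\subset\Delta_P$ and $R=R_J$. For $x\in X_R^\circ(k)$ write $r_x=r_g$, where $g\in G(k)$ represents $x$. Changing $g$ translates $r_gf$ by an element of $G_R(k)$. So we may define
\begin{equation}\label{ThetaJ}
\Theta^J(f)=\sum_{x\in X_R^\circ(k)}\Theta_{P_R}(r_xf)=\sum_{Q\subset R}\theta_Q(u_Q^Jf).
\end{equation}
Here the $u^J_Q$ are chosen at one place as in \eqref{unity} for the group $G_R$, and the second equality follows from Proposition \ref{restrict}. The functional $\Theta^J$ is $G(k)$-invariant, and $\Theta^\emptyset=\Theta_P$. Put
\begin{equation}\label{ev}
\ev_0(f)=\sum_{J\subset\Delta_P}(-1)^{|J|}\Theta^J(f),\qquad\ev_x(f)=\ev_0(r_xf)\quad\text{for }x\in X_R^\circ(k).
\end{equation}
In the second formula $\ev_0$ is taken on the slice $X_{P_R}$. For $R=P$ the slice is a point, so (1) holds.

Restriction to slices is transitive, and therefore
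$$\sum_{x\in X_{R_J}^\circ(k)}\ev_x(f)=\sum_{J'\supset J}(-1)^{|J'|-|J|}\Theta^{J'}(f).$$
Summing over $J$, all terms with $J'\neq\emptyset$ cancel. So $\sum_{x\in X_P(k)}\ev_x=\Theta_P$, and (3) follows from Step 1.

\smallskip
\emph{Step 3. Locality.}
If $f_v$ vanishes near $x$, then $r_xf_v$ vanishes near the vertex of the slice. So it suffices to prove (2) for $x=0$. By Proposition \ref{locality}(3), we may assume that some $\|p_\alpha\|$ is bounded below on the support of $f_v$. Proposition \ref{cancel} then gives $\Theta^J(f)=\Theta^{J\cup\{\alpha\}}(f)$ for all $J$. The terms of $\ev_0(f)$ cancel in pairs.

\smallskip
\emph{Step 4. Uniqueness.}
Let $\ev'_x$ be another such system. By (1), (2) and (3), the sum $\sum_x\ev'_x$ equals $\theta_Q$ on $\mC_Q$. So it equals $\Theta_P$. Fix $x$, a function $f=\otimes f_v$ and a place $v$. Only finitely many rational points lie in the closure of the support of $f$. Let $\phi$ be the characteristic function of a compact open neighborhood of $x$ in $X_P(k_v)$ that contains none of them other than $x$. Then $\phi f$ is a Schwartz function by Proposition \ref{locality}(2). Property (2) gives
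$$\ev'_x(f)=\ev'_x(\phi f)=\Theta_P(\phi f),$$
and the same holds for $\ev_x(f)$.
\end{proof}

It remains to prove the two propositions.

\begin{Prop}\label{two}
If $f\in\mC_Q\cap\mC_{Q'}$, then $\theta_Q(f)=\theta_{Q'}(f)$.
\end{Prop}

\begin{proof}
Mellin inversion on $A(k)\backslash A(\A)$ gives
\begin{equation}\label{inversion}
\theta_Q(gf)=\int_{\re\chi=\sigma_Q}E(\mF_{P,Q}f,\chi)(g)\,d\chi
\end{equation}
for $\sigma_Q$ deep in the chamber of $Q$. Consider the function $d(g)=\theta_Q(gf)-\theta_{Q'}(gf)$ on $G(k)\backslash G(\A)$, which has moderate growth. By \eqref{ZF}, its constant term along $B$ is
$$\int_{\re\chi=\sigma_Q}Z(gf,\chi)\,d\chi-\int_{\re\chi=\sigma_{Q'}}Z(gf,\chi)\,d\chi.$$
Both contours lie in the tube $\Omega_{Q,Q'}$, whose base is convex, and $gf\in\mC_Q\cap\mC_{Q'}$. By Corollary \ref{tube} and Cauchy's theorem, this constant term is zero.

Now take a standard parabolic subgroup other than $B$, possibly $G$ itself. The constant term along it of each series in \eqref{inversion} is a sum of Eisenstein series on the Levi factor, induced from characters of parabolic subgroups that need not be proper. As the Levi factor is not a torus, these series are orthogonal to its cusp forms. So all cuspidal components of $d$ vanish. A function of moderate growth with this property is zero \cite[I.3.7]{MW}.
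\end{proof}

\begin{Prop}\label{cancel}
Let $f=\otimes f_v$, and suppose that $\|p_\alpha\|$ is bounded below on the support of $f_v$ for some place $v$. Then $\Theta^J(f)=\Theta^{J\cup\{\alpha\}}(f)$ for all $J\subset\Delta_P$.
\end{Prop}

\begin{proof}
First let $J=\emptyset$, and put $R=R_{\{\alpha\}}$. By Proposition \ref{locality}(1), we may replace the hypothesis by the condition that $\mF_{P,Q}f_v\in\mS_c(X_Q^\circ(k_v))$ for some $Q\subset R$. For $x\in X_R^\circ(k)$, Proposition \ref{restrict} shows that $\mF_{P_R,Q_R}r_xf_v$ has compact support. So $r_xf\in\mC_{Q_R}$. Breaking $\theta_Q$ into sums over the fibers of $X_Q^\circ\to X_R^\circ$, we get
$$\Theta_P(f)=\theta_Q(f)=\sum_{x\in X_R^\circ(k)}\theta_{Q_R}(r_xf)=\sum_{x\in X_R^\circ(k)}\Theta_{P_R}(r_xf)=\Theta^{\{\alpha\}}(f).$$

For general $J$ we may assume that $\alpha\notin J$. For $x\in X^\circ_{R_J}(k)$, the function $r_xf$ satisfies the hypothesis on the slice, by \S\ref{varieties}. Apply the first case to it and sum over $x$.
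\end{proof}

\section{Modulations and residues}\label{sec:appl}

By property (2), $\ev_x$ factors through the tensor product of the spaces of germs at $x$. We record two consequences.

\begin{Cor}
If $\phi$ is locally constant on $X_P(\A)$, then $\ev_x(\phi f)=\phi(x)\ev_x(f)$. Hence $\Theta_P$ is invariant under the group generated by $G(k)\times A(k)$ and by all the operators
$$f\mapsto\mF_{Q,P}\big(\psi(p)\cdot\mF_{P,Q}f\big),\qquad Q\in\mP(M),\quad p\in k[X_Q].$$
\end{Cor}

\begin{proof}
On a compact open set containing $x$ and the support of $f$, the function $\phi$ is a polynomial in locally constant functions $\phi_v$ on single factors $X_P(k_v)$. Each $\phi_v-\phi_v(x)$ vanishes near $x$, so the first claim follows from (2). The second follows from the first and (3), because $\psi(p(y))=1$ for $y\in X_Q(k)$.
\end{proof}

For the cone of \cite{GG}, the functions $\psi(p)$ with $p$ linear give the action of the unipotent radical of the Siegel parabolic subgroup of $E_7$. The corollary is thus a version, for every $X_P$, of the automorphy of the minimal representation. Groups generated by operators of this kind are studied in \cite{Mod}.

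Now let $P$ be maximal, and regard $\re\chi$ as a real number that is positive in the chamber of $P$. The series $E(f,\chi)$ continues rationally and equals $E(\mF_{P,\bar P}f,\chi)$ \cite{BL}. Its only cuspidal component is the one along $B$, so it is holomorphic wherever its constant term along $B$ is \cite[I.4.10]{MW}.

\begin{Prop}
If $P$ is maximal, then $E(f,\chi)$ has no poles with $\re\chi=0$, and
$$\ev_0(f)=\int_{\re\chi\ll0}E(f,\chi)(1)\,d\chi-\int_{\re\chi=0}E(f,\chi)(1)\,d\chi.$$
In particular, the sum of the residues in $\re\chi<0$ depends only on the germs of the $f_v$ at the vertex.
\end{Prop}

\begin{proof}
The space $\mS(X_P(\A))$ is the sum of $\mC_P$ and $\mC_{\bar P}$. If $f\in\mC_P$, Theorem \ref{poles} shows that there are no poles with $\re\chi\le0$, and both sides vanish. If $f\in\mC_{\bar P}$, there are no poles with $\re\chi\ge0$. Then \eqref{inversion} shows that the right side is $\theta_{\bar P}(f)-\theta_P(f)$, which is $\ev_0(f)$.
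\end{proof}

For the cone of \cite{GG} one has $s_i\in\{2,5\}$, and the poles in question can lie only at $\chi^{\beta_i}=|\cdot|^{-6}$ and $\chi^{\beta_i}=|\cdot|^{-3}$. They match the two kinds of germs found there, the constant ones and those homogeneous of degree $-3$.

\section{Number fields}\label{sec:nf}

Let $k$ be a number field and $\psi$ the standard character of $k\backslash\A$. Global $L$-functions now include their archimedean factors.

For an archimedean place $v$, let $K_v$ be the maximal compact subgroup defined by the pinning. Identify the unramified characters of $A(k_v)$ with $\mf a$. By a tube we mean a set on which $\re\chi$ is bounded. Let $\xi$ be an entire function on $\mf a$ with polynomial growth on every tube. Let $f_\xi$ be the $K_v$-invariant function on $X_P^\circ(k_v)$ with Mellin transform $\xi L_P\varphi^\circ$. It exists because $L_P$ decays exponentially in $|\im\chi|$, by Stirling's formula.

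We take for $\mS(X_P(k_v))$ the span of the $G(k_v)$-translates of the $f_\xi$. When $X_P$ is a vector space and $G=SL_n$, the case $\xi=1$ is the Gaussian. Since (N4) holds at $v$, the operator $\mF_{P,Q}$ sends $f_\xi$ to the function on $X_Q^\circ(k_v)$ attached to the same $\xi$. The spaces $\mC_Q$ are defined using finite places only.

\begin{Thm}
With these archimedean test functions, \eqref{ThetaJ} and \eqref{ev} define functionals $\ev_x$ that satisfy (1) and (3) of Theorem \ref{main}, and satisfy (2) for every finite place $v$. All the sums converge absolutely.
\end{Thm}

\begin{proof}
Steps 1--3 use the elements $u_Q$ and Proposition \ref{locality} at finite places only. Four further points have to be checked.

\smallskip
\emph{Classes.} Let $f=gf_\xi$ and $B'=w^{-1}Bw$. Let $t\in T(k_v)$ be the Iwasawa component of $g$ with respect to $B$. By (N4),
$$c_{B'}(f,\chi)=\xi(\chi)\,(w\lambda_\chi)(t)\,\delta_B^{1/2}(t).$$
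The character $w\lambda_0$ is the image of $\lambda_0$ in the abstract Cartan group, so it is constant on each component of $\mB$. The components of $wz$ are the restrictions to $B'$ of Chern classes of line bundles on $\mB$. So this family is geometric on the global variety $\tilde S$. Theorem \ref{poles} and Corollary \ref{tube} therefore hold with the same proofs.

\smallskip
\emph{Restriction to slices.} By the Iwasawa decomposition, $r_gf_\xi$ is a $G_R(k_v)$-translate of $r_tf_\xi$ for some $t$ in the center of $M_R$. By \eqref{partial}, $r_tf_\xi=f_{\xi'}$, where
$$\xi'(\chi')=\int\xi(\chi_1\eta)\,L^R(\chi_1\eta)\,(\chi_1\eta\,\delta_R^{1/2})(t)\,d\eta.$$
The integrand decays exponentially in the $|\im\la\chi_1\eta,\beta_i\ra|$ for $i$ occurring in $L^R$, and these $\beta_i$ span $X_*(A/A_R)\otimes\mathbb R$. So the integral does not depend on $\chi_1$, and it is entire and of polynomial growth on tubes. The formula is the same for all $Q\subset R$. This proves Proposition \ref{restrict} at $v$.

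\smallskip
\emph{Convergence.} Move the contour in the Mellin inversion formula for $f_\xi$ within the closed chamber of $P$. This bounds $f_\xi$ by a multiple of $\prod_\alpha\|p_\alpha\|^{-n}(1+\|p_\alpha\|)^{-n'}$, for a fixed $n$ and every $n'$. So an adelic Schwartz function $f$ has a nonnegative majorant $f^+$ that changes by a bounded factor under a neighborhood of $1$ in $A(\A)$, and whose Mellin transform converges at a real point $\sigma$ deep in the chamber.

Hence $\sum_{t\in A(k)}f^+(tx)\ll f^+_\sigma(x)$, and $\sum_{x\in X_P^\circ(k)}|f(xg)|$ is bounded by a convergent Eisenstein series. The sums $\theta_Q(gf)$ thus converge absolutely and have moderate growth. By the last expression in \eqref{ThetaJ}, applied on each slice, the sum $\sum_x\ev_x(f)$ also converges absolutely.

\smallskip
\emph{The contour shift in Proposition \ref{two}.} Fix a weight $\beta$ of $A^\vee$ on $\mf u_P$. Let $\mf g[j]$ be the subspace of weight $\beta$ on which $h$ acts by $-2j$, and put $\mf n[j]=\mf n_{B'}\cap\mf g[j]$. Apply the functional equation to the factors of $a_{B'}$ of weight $-\beta$. Up to $\epsilon$-factors, $a_{B'}$ becomes a product of powers of the functions $L(1+j,\chi^\beta)$, with exponents
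$$\dim\mf n[j]+\dim\big(\mf g[j+1]/\mf n[j+1]\big)-\dim\big(\mf g[j]/\mf z\cap\mf g[j]\big).$$
These exponents are nonnegative, because $\ad e$ maps $\mf g[j+1]$ onto a complement of $\mf z\cap\mf g[j]$ and maps $\mf n[j+1]$ into $\mf n[j]$. Their sum over $j$ is the multiplicity of $\beta$ in $\mf z$, which is positive.

Only characters $\chi$ of bounded conductor that are unramified at infinity contribute. By Stirling's formula and the convexity bound, each $a_{B'}$, multiplied by a fixed product of linear functions of $\chi_\infty$ that clears its poles, decays exponentially in $|\im\chi_\infty|$ on tubes. The factors $c_{B'}(f_v,\chi_v)$ have at most polynomial growth. Since $Z(gf,\chi)$ is holomorphic on $\Omega_{Q,Q'}$, Cauchy's estimates allow us to divide by the linear factors. So $Z(gf,\chi)$ decays exponentially on any tube whose base is a compact subset of the base of $\Omega_{Q,Q'}$. This justifies the shift of contour, and the rest of the proof is unchanged.
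\end{proof}

\end{document}
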